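# The permeability of a dilute random bed of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the dilute expansion of the Darcy permeability of a random bed of fixed spheres, for equilibrium hard spheres and for Poisson spheres. This justifies the $\phi^{1/2}$ correction predicted by Brinkman in 1947 and the $\phi\ln\phi$ correction predicted by Childress, Howells and Hinch in the 1970s. We also determine the terms of order $\phi$ and $\phi^{3/2}\ln\phi$, with remainder $O(\phi^{3/2})$. No minimal gap between the spheres is assumed.

## 1. Introduction

Fix $b\ge0$. Let $X\subset\mathbb R^3$ be the stationary hard-core Gibbs point process with exclusion distance $b$ and small activity $z$. Let $n$ be its intensity and $\phi=4\pi n/3$. The unit balls $B_x=B(x,1)$, $x\in X$, are held fixed in a Stokes fluid of unit viscosity. The case $b=2$ is the equilibrium hard-sphere bed of volume fraction $\phi$. The case $b=0$ is the Poisson model.

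Let $\mathcal S$ be the space of stationary divergence-free random fields $v$ with $\mathbb E(|v|^2+|\nabla v|^2)<\infty$. Let $\mathcal V\subset\mathcal S$ consist of those vanishing on all the balls. The permeability is given by the usual cell problem (see [BK, RT]):
$$K=\sup_{v\in\mathcal V}\big(2e\cdot\mathbb Ev-\mathbb E|\nabla v|^2\big).\tag{1.1}$$
By isotropy, $K$ does not depend on the unit vector $e$. The mean force per sphere, divided by the Stokes drag at the same mean velocity, is
$$F=(6\pi nK)^{-1}.$$

### Previous results

Brinkman's effective-medium argument [Br] predicts $F\approx1+3(\phi/2)^{1/2}$. Childress [Ch], Howells [Ho] and Hinch [Hi] refined this to
$$F=1+\tfrac3{\sqrt2}\phi^{1/2}+\tfrac{135}{64}\phi\ln\phi+O(\phi).$$
The coefficient of $\phi$ for hard spheres is usually quoted as $16.456$; see [KR]. These derivations are formal: they resum divergent series or truncate hierarchies of averaged equations.

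The rigorous results stop at leading order. Beliaev and Kozlov [BK] derived Darcy's law for random media. Giunti [Gi] obtained Darcy's law with $F=1$ for Poisson spheres of vanishing volume fraction. Höfer and Jansen [HJ] obtained optimal rates and Gaussian fluctuations for a cloud whose size is comparable to the screening length, again with the uncorrected Stokes drag. The variational bounds of [RT] do not capture the $\phi^{1/2}$ term. Periodic arrays behave differently, with a correction of order $\phi^{1/3}$ [Ha].

For freely moving particles, higher-order dilute expansions have been proved for the effective viscosity [GM, DG1], and recently for the settling speed [DG2]. There the coefficients come from Stokes flows past finite clusters. For fixed particles, even the renormalized two-sphere Stokes integral diverges linearly, and the first correction is a collective screening effect. To my knowledge, no correction to $F=1$ has been proved for these random beds.

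### The result

Consider the least value of $\int|\nabla u|^2$ among divergence-free $u\in L^6(\mathbb R^3)$ equal to $e$ on $B_0\cup B_y$. Let $12\pi\,d(r)$ be its average over $|y|=r$. Thus $d$ is the orientation-averaged drag factor of a rigid pair of spheres. Let $\gamma$ be Euler's constant.

**Theorem.** *For every $b\ge0$, as $\phi\to0$,*
$$\boxed{F=1+\frac3{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\ln\phi+C_b\,\phi+\frac{6885}{128\sqrt2}\,\phi^{3/2}\ln\phi+O(\phi^{3/2}),}$$
*where $C_b=C_2+3\int_2^b(1-d(r))\,r^2dr$ and*
$$C_2=\frac{667}{128}+\frac{135}{32}\gamma+\frac{135}{64}\ln2+\frac{459}{64}\ln3+3\int_2^\infty\Big(d(r)-1+\frac1r-\frac9{8r^2}+\frac{45}{32r^3}\Big)r^2dr .$$

The $\phi^{3/2}\ln\phi$ term contains a three-sphere contribution, and I know of no earlier formal derivation of it. The constant $C_2$ does not agree with the quoted value $16.456$. Section 8 discusses this.

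### Method

The starting point is the idea of Gérard-Varet and Mecherbet [GM]. They test the equation against an explicit superposition of one-sphere flows. Each amplitude is corrected by *the sum of the fields of the other spheres minus its mean-field integral*. Duality then makes the error in the effective coefficient smaller than the error in the test field.

We iterate this correction. For a Poisson process, iterating "sum minus integral" produces multiple Wiener–Itô integrals, whose orthogonality controls the long-range terms. Such series were used formally for random media in [CM]. Following [Ho, Hi], we build them from Brinkman flows with screening length $\alpha^{-1}$, where
$$\alpha=(6\pi z)^{1/2}.$$
Reflections are written as orthogonal projections, as in [HV]. Hard spheres are represented by a Poisson process through the construction of [FFG].

The resulting field satisfies both the boundary condition and the equation up to $O(\alpha^{5/2})$ in energy norm (Sections 4 and 5). Duality squares this error (Section 6). Section 7 evaluates the remaining deterministic integrals.

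Throughout, $z$ is small, and constants in $\lesssim$ and $O(\cdot)$ depend only on $b$.

## 2. Brinkman flows

In this section $\alpha=0$ is also allowed. Let $\mathcal H$ be the Hilbert space of divergence-free fields in $L^6(\mathbb R^3)$ of finite norm $\|\cdot\|$, for the inner product
$$\langle u,v\rangle=\int\nabla u:\nabla v+\alpha^2u\cdot v .$$
By Sobolev's inequality, $\|u\|$ controls the $H^1$ norm on any ball of fixed radius, uniformly in $\alpha$. The Green tensor is
$$G(x)=G_\alpha(x)=\frac{\beta_\perp(\alpha|x|)(\mathrm{Id}-\hat x\otimes\hat x)+\beta_\parallel(\alpha|x|)\,\hat x\otimes\hat x}{4\pi|x|},$$
$$\beta_\perp(s)=\frac{(1+s+s^2)\mathrm e^{-s}-1}{s^2},\qquad\beta_\parallel(s)=\frac{2-2(1+s)\mathrm e^{-s}}{s^2}.$$
These functions are entire, with $\beta_\perp=\frac12-\frac23s+O(s^2)$ and $\beta_\parallel=1-\frac23s+O(s^2)$. Put
$$q(x)=(1+|x|)^{-1},\qquad g(x)=q(x)(1+\alpha|x|)^{-2}.$$
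For $k\le2$ we have
$$|\nabla^kG|\lesssim g\,q^k\quad(|x|\ge1),\qquad\Big|\nabla^k\Big(G_\alpha-G_0+\frac\alpha{6\pi}\mathrm{Id}\Big)\Big|\lesssim\alpha^2|x|^{1-k}\quad(\alpha|x|\le2).\tag{2.1}$$
For $\alpha>0$ we shall use
$$\int g^2\lesssim\alpha^{-1},\quad\int g^3\lesssim|\ln\alpha|,\quad\int q^4\lesssim1,\quad\iint g(x)^2g(y)^2g(x-y)\lesssim\alpha^{-1}.\tag{2.2}$$
The last bound follows from Young's inequality and $\int g^{5/2}\lesssim\alpha^{-1/2}$. By a change of variables, the exponents $2,2,1$ may be permuted.

For a finite set $A$, write $B_A=\bigcup_{x\in A}B_x$.

**Lemma 1.** *(i) A divergence-free $H^1$ field on $B(x,\rho)$ has a divergence-free extension supported in $B(x,\rho+1)$. The extension is bounded in $H^1$, with a constant depending only on $\rho$.*

*(ii) Let $A$ be finite and let $u\in H^1_{\rm loc}(\mathbb R^3)$ be divergence-free. There is a divergence-free field $\mathrm{Ext}_Au$, equal to $u$ on $B_A$ and supported within distance $5$ of $A$, such that*
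$$\|\mathrm{Ext}_Au\|_{H^1}^2\lesssim|A|^4\sum_{x\in A}\|u\|^2_{H^1(B(x,5))}.$$

*Proof.* (i) Extend, cut off, and remove the divergence with Bogovskii's operator on the annulus. This is possible because the flux through the inner sphere is zero.

(ii) Take a smooth $\chi$ with $0\le\chi\le1$ and $|\nabla\chi|\lesssim1$, equal to $1$ within distance $3$ of $A$ and to $0$ beyond distance $4$. Cover $\operatorname{supp}\nabla\chi$ by $O(|A|)$ open balls of radius $1/2$ centred on it. Let $S$ be a component of their union. The field $1_S\nabla\chi$ is smooth, curl-free and compactly supported, so it is the gradient of a test function. Hence $\int_S\nabla\chi\cdot u=0$.

Split $1_S\nabla\chi\cdot u$ among the balls, and transfer the masses of the pieces along a spanning tree of their intersection graph. This writes it as a sum of mean-zero functions supported in the concentric unit balls, each of $L^2$ norm $\lesssim|A|^{1/2}\|\nabla\chi\cdot u\|_{L^2}$. These unit balls do not meet $B_A$. Solve the divergence equation in each of them, and subtract the solutions from $\chi u$. ∎

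We always take the extension of least $H^1$ norm, which makes it measurable and translation covariant.

Say that $u\in\mathcal H$ is *carried by* a bounded open set $S$ if it is orthogonal to all fields of $\mathcal H$ vanishing on $S$. Then $\langle u,v\rangle$ depends only on $v|_S$. By Lemma 1(i), it is therefore defined for every divergence-free $v\in H^1_{\rm loc}$.

Let $P_A$ be the orthogonal projection onto the fields carried by $B_A$. We write $P_x$ and $P_{xy}$ when $A$ has one or two points. The field $P_Av$ is the extension of $v|_{B_A}$ of least norm, so it too is defined for such $v$, in particular for constants.

If $u$ is carried by $B(x,\rho)$, Lemma 1(i) and Hahn–Banach give $u=G*\mu$. Here $\mu$ is supported in the closed ball and $\|\mu\|_{H^{-1}}\lesssim_\rho\|u\|$. Thus (2.1) gives $\|P_xP_y\|\lesssim g(x-y)$.

Fix $L\ge b+12$ such that $\|P_xP_y\|\le\frac12$ for $|x-y|>L$. Call $u$ *centred at* $x$ if it is carried by $B(x,L+1)$, and put $|v|_x=\|v\|_{H^1(B(x,L+5))}$. For $u$ centred at $x$, the same argument gives
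$$|u|_y\lesssim g(x-y)\|u\|,\qquad|\langle u,v\rangle|\lesssim\|u\|\,|v|_x .\tag{2.3}$$

**One sphere.** Let $\kappa=6\pi(1+\alpha+\alpha^2/3)$. Define a probability measure $m$ by
$$\kappa m=6\pi(1+\alpha)\,\mathrm{Unif}(\partial B_0)+2\pi\alpha^2\,\mathrm{Unif}(B_0).$$
For constant $\xi$, the generalized Faxén law [Ho] states that
$$P_0\xi=\kappa\,G*(m\xi),\qquad\langle P_0\xi,v\rangle=\kappa\,\xi\cdot\bar v,\qquad\bar v:=\int v\,dm.\tag{2.4}$$
To check this, write $G*(m\xi)=\alpha^{-2}\operatorname{curl}\operatorname{curl}(\Psi\xi)$ with $\Psi=m*\frac{1-\mathrm e^{-\alpha|x|}}{4\pi|x|}$. In $B_0$, the terms in $\sinh(\alpha|x|)/|x|$ from the two parts of $m$ cancel. This leaves $\kappa\Psi=\text{const}-\alpha^2|x|^2/4$, so $\kappa G*(m\xi)=\xi$ there. The case $\alpha=0$ follows by a limit.

**Two spheres.** Put $\delta_{xy}=P_xe+P_ye-P_{xy}e$. For $|x-y|>L$,
$$\delta_{xy}=\psi_{xy}+\psi_{yx},\qquad\psi_{xy}:=P_xP_ye-P_xP_yP_xe+P_xP_yP_xP_ye-\cdots.\tag{2.5}$$
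Indeed, both sides of the identity are carried by $B_x\cup B_y$, and they have the same images under $P_x$ and under $P_y$.

## 3. The Poisson representation

### 3.1 Construction of the bed

Let $\eta$ be a Poisson process of marked points $(x,s_x,t_x)$, with $x\in\mathbb R^3$, $s_x<0$ and $t_x>s_x$, of intensity
$$\nu=z\,\mathrm e^{-(t-s)}\,dx\,ds\,dt.$$
We use the same letter for a point and its position. Call $x$ *active* if $t_x>0$, and let $a(x)$ be the indicator of this event. Active points have spatial intensity $z$.

Call $y$ a *parent* of $x$, written $y\to x$, if $|x-y|<b$ and $s_y<s_x<t_y$. The possible parents of any point have $\nu$-measure $zV_b$, where $V_b=4\pi b^3/3$. Of two active points at distance less than $b$, exactly one is a parent of the other.

When $zV_b<1$, every point has finitely many ancestors. Declare recursively that a point is *kept* if none of its parents is kept. The kept active points form the stationary state at time $0$ of the hard-core birth-and-death process, and their law is the Gibbs measure [FFG]. We take them as $X$. Allowing the fields in (1.1) to depend on $\eta$ does not change $K$, as one sees by conditioning on $X$.

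We use the following standard facts [LP, Chapters 4, 12, 18]. The Mecke formula states that
$$\mathbb E\sum^{\ne}_{x_1,\dots,x_k\in\eta}Y(x_1,\dots,x_k;\eta)=\int\mathbb E\,Y(x_1,\dots,x_k;\eta+x_1+\dots+x_k)\,d\nu^k .$$
Let $D_xY=Y(\eta+x)-Y(\eta)$, and let $D_A$ be the iterated difference over a finite set $A$. Let $I_j(k)$ be the multiple Wiener–Itô integral of a kernel $k\in L^2(\nu^j)$, not necessarily symmetric.

- Integrals of different orders are orthogonal, and $\mathbb E|I_j(k)|^2=j!\,\|\mathrm{sym}\,k\|_{L^2}^2$.
- For integrable $k$, $I_1(k)=\sum_{x\in\eta}k(x)-\int k\,d\nu$.
- $D_xI_j(k)$ is the sum of the $j$ integrals obtained by freezing one variable at $x$.
- Every $Y\in L^2$ has the expansion $\sum_jI_j(\mathbb ED^jY)/j!$. Its *degree* is the largest $j$ that occurs.
- For $Y$ of finite degree, $\mathbb E[I_j(k)Y]=\int\mathbb E[I_{j-1}(k(x,\cdot))D_xY]\,\nu(dx)$.

Statements involving added points hold for almost every choice of those points.

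Let $Q=[0,1)^3$. For stationary fields put
$$\|v\|_2^2=\mathbb E\int_Q|v|^2,\qquad\|v\|_{1,2}^2=\|v\|_2^2+\|\nabla v\|_2^2.$$
The projections onto the terms of the expansion preserve $\mathcal S$ and commute with $\nabla$. We write $v_{\le3}$ for the part of degree at most $3$. We abbreviate
$$\int_*(\cdots)=\int_{x\in Q}a(x)(\cdots)\,\nu(dx),$$
an integral of total mass $z$. In a translation-invariant double integral, the restriction to $Q$ may be moved from one variable to the other. We call this *mass transport*.

Call $y$ a *neighbour* of $x$ if $y\to x$, or if $y$ is active and $|x-y|\le L$. Let $T_k(x)$ count the tuples $(y_1,\dots,y_k)$ of distinct points of $\eta-x$ in which each $y_i$ is a neighbour of $x$ or of an earlier $y_j$. The set of possible tuples has $\nu^k$-measure $O_k(z^k)$.

Let $p(x)$ be the number of parents of $x$, and let $\varepsilon_x=1\{x\text{ is not kept}\}$. Then
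$$|\varepsilon_x-p(x)|\le T_2(x),\qquad p^2\le p+T_2,\qquad T_2^2\lesssim T_2+T_3+T_4.\tag{3.1}$$
For the first inequality, the case $p=0$ is trivial. If $p=1$ and $x$ is kept, then its parent has a parent. If $p\ge2$, then $T_2\ge p(p-1)\ge p$. The other two inequalities follow by listing the distinct points in a pair of tuples. In particular,
$$n=z-V_bz^2+O(z^3).\tag{3.2}$$

### 3.2 A Poincaré inequality

The bed contains arbitrarily large holes, so there is no uniform Poincaré inequality on $\mathcal V$. We show that one does hold for the part of low degree.

Let $\ell=z^{-1/3}$ and $Q_\ell=[0,\ell)^3$, and let $N$ be the number of active points in $Q_\ell$. Let $J$ be the least integer $j\ge2$ such that $B(0,j\ell)$ contains an active point $x$ with $s_x>-1$ and no parent. Such a point belongs to $X$. Put $\omega=J^5(1+N)$.

**Lemma 2.** *If $Y$ is Hilbert-valued of degree at most $3$, and $|A|\le5$, then*
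$$\mathbb E\big[\omega(\eta+A)|Y|^2\big]\lesssim\mathbb E|Y|^2.$$

*Proof.* Let $\nu(\mathcal O)<\infty$, and let $\eta^\circ$ be the part of $\eta$ outside $\mathcal O$. Fourth differences of $Y$ vanish, so
$$Y(\eta)=\sum_{A'\subset\eta\cap\mathcal O,\ |A'|\le3}D_{A'}Y(\eta^\circ).$$
Expand $D_{A'}Y$ in Wiener–Itô integrals of $\eta\cap\mathcal O$ and evaluate at the empty configuration. This gives
$$D_{A'}Y(\eta^\circ)=\sum_{i\le3}\frac{(-1)^i}{i!}\int_{\mathcal O^i}\mathbb E[D_{A'\cup A''}Y\mid\eta^\circ]\,\nu^i(dA'').$$
Also $\int\mathbb E|D_{A'}Y|^2\nu^k(dA')\lesssim\mathbb E|Y|^2$ for $k\le3$. Let $U\ge0$ depend only on $\eta\cap\mathcal O$. Cauchy–Schwarz, the Mecke formula and independence now give
$$\mathbb E[U|Y|^2]\lesssim(1+\nu(\mathcal O))^3\sup_{|A'|\le3}\mathbb E\big[(1+\eta(\mathcal O))^3U(\eta+A')\big]\ \mathbb E|Y|^2.\tag{3.3}$$

We have $\omega\lesssim(1+N)^2+\sum_{j\ge2}j^91_{J>j}$. For the first term, apply (3.3) with $\mathcal O$ the set of possible active points in $Q_\ell$, which has measure $1$.

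The event $\{J>j\}$ is determined by the points in $\mathcal O=\{|x|<j\ell+b,\ t_x>-1\}$, which has measure $O(j^3)$. The ball $B(0,j\ell)$ contains at least $cj^3$ cubes of side $\ell$ at mutual distances at least $\ell>2b$. For each cube, consider the event that its $b$-neighbourhood contains exactly one point with $t_x>-1$, and that this point lies in the cube, is active, and has $s_x>-1$. These events are independent, have probability at least $c$, and each implies $J\le j$. Eight added points affect at most eight of them. Hence
$$\mathbb P\big(J(\eta+A+A')>j\big)\lesssim\mathrm e^{-c'j^3}.$$
Apply (3.3) and Cauchy–Schwarz, and sum over $j$. ∎

**Lemma 3.** *For $v\in\mathcal V$,*
$$\mathbb E\Big[J^{-5}\sup_{x\in Q_\ell}|v|_x^2\Big]\lesssim\ell^3\|\nabla v\|_2^2,\qquad\alpha\|v_{\le3}\|_2\lesssim\|\nabla v\|_2 .$$

*Proof.* On $B'=B(0,2J\ell)$, the scale-invariant Sobolev–Poincaré inequality gives $\|v-c\|_{L^6(B')}\lesssim\|\nabla v\|_{L^2(B')}$, where $c$ is the average of $v$. Since $v$ vanishes on a unit ball in $B'$, the same bound holds for $|c|$. Thus $\sup_{Q_\ell}|v|_x\lesssim\|\nabla v\|_{L^2(B')}$. The first expectation is therefore $\lesssim\sum_jj^{-5}(j\ell)^3\|\nabla v\|_2^2$.

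Using this, Lemma 2 and $\ell^3=6\pi\alpha^{-2}$, we get
$$\|v_{\le3}\|_2^2=\mathbb E\int_Qv_{\le3}\cdot v\le\Big(\mathbb E\,J^5\!\int_Q|v_{\le3}|^2\Big)^{1/2}\big(\mathbb E\,J^{-5}|v|_0^2\big)^{1/2}\lesssim\alpha^{-1}\|v_{\le3}\|_2\|\nabla v\|_2 .\qquad∎$$

## 4. The test field

Set $\psi(x,y)=0$ if $x$ is not active. For active $x$, set
$$\psi(x,y)=\begin{cases}P_xe&\text{if }y\to x,\\ \frac12\delta_{xy}&\text{if $y$ is active and }b\le|x-y|\le L,\\ \psi_{xy}&\text{if $y$ is active and }|x-y|>L,\\0&\text{otherwise.}\end{cases}$$
The first case cancels the flow due to a sphere that has a parent. Define
$$k_1(x)=-a(x)P_xe,\qquad k_2=\psi,\qquad k_3(x,y,y')=-a(x)P_x\psi(y,y'),$$
$$W_j=I_j(k_j),\qquad w=e+W_1+W_2+W_3 .$$

Put $\psi'(x,y)=\psi(x,y)-a(x)a(y)P_xP_ye$ and
$$\Gamma(x,y)=a(x)\,g(x-y)\,1\{y\text{ is active or }y\to x\}.$$
Both $\psi(x,y)$ and $\psi'(x,y)$ are centred at $x$. By (2.2) and (2.5),
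$$\|\psi(x,y)\|\lesssim\Gamma(x,y),\qquad\|\psi'(x,y)\|\lesssim\Gamma(x,y)g(x-y),\qquad\sup_x\int\Gamma(x,y)^2\nu(dy)\lesssim\alpha.\tag{4.1}$$

**Lemma 4.** *The field $w$ belongs to $\mathcal S$, and the following hold.*

*(a) $\|W_j\|_{1,2}^2\lesssim\alpha^j$ and $\|\nabla W_2\|_2^2\lesssim\alpha^3$.*

*(b) Uniformly in $x$ and in finite sets $A$,*
$$\mathbb E|W_j(\eta+A)|_x^2\lesssim(1+|A|)^6,\qquad\mathbb E|W_j(\eta+A)-\mathbb EW_j(\eta+A)|_x^2\lesssim\alpha(1+|A|)^6.$$

*(c) For active $x$,*
$$w(\eta+x)=(e-P_xe)+I_1(h_x)+(W_2-P_xW_2)+Z_x+W_3,\tag{4.2}$$
*where $h_x(y)=k_1(y)+\psi(x,y)+\psi(y,x)$ and*
$$Z_x=-I_2\Big((y,y')\mapsto a(y)P_y\big(\psi(x,y')+\psi(y',x)\big)\Big).$$
*Moreover $\mathbb E|Z_x|_x^2\lesssim\alpha^3$, and $h_x(y)=0$ on $B_x$ unless $y\to x$.*

*Proof.* Regard a position $x_0$ as an active point. By (2.3) and (4.1),
$$|k_j(x_1,\dots,x_j)|_{x_0}\lesssim\prod_{i=1}^j\Gamma(x_{i-1},x_i).$$
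Integrate the square over any $i$ of the variables $x_1,\dots,x_j$. For each integrated variable keep only the factor linking it to its predecessor, and integrate from last to first. The result is $O(\alpha^i)$, uniformly in the other variables.

This gives the first bound in (a). It also gives (b): $W_j(\eta+A)$ is a sum of $O((1+|A|)^3)$ integrals with some variables frozen in $A$, and the fully frozen terms form its mean. By mass transport,
$$\|\nabla W_2\|_2^2\lesssim\int_*\int\|\psi(x,y)\|^2\nu(dy)\lesssim z\alpha.$$

Formula (4.2) is the rule for $D_xI_j$. The kernel of $Z_x$ has $|\cdot|_x$-norm
$$\lesssim a(y)g(x-y)\big(g(x-y)\Gamma(x,y')+g(y-y')\Gamma(y',x)\big).$$
By (2.2), its square has integral $\lesssim z\alpha+z^2\alpha^{-1}\lesssim\alpha^3$.

Finally, if $y$ is active and $|x-y|\ge b$, then $h_x(y)=P_xe-P_{xy}e$, which vanishes on $B_x$. In every other case with $y\not\to x$, we have $h_x(y)=0$ identically. ∎

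**Lemma 5 (boundary error).** *There is $\zeta\in\mathcal S$ with $w-\zeta\in\mathcal V$ and $\|\zeta\|_{1,2}^2\lesssim\alpha^5$.*

*Proof.* Join active points at distance at most $L$, and call the components *clusters*. By Cayley's formula, the connected unordered $k$-point sets meeting $Q$ have total intensity at most $(Cz)^k$. So all clusters are finite.

For each cluster $A$ we define a divergence-free $\zeta_A$, supported within distance $5$ of $A$ and equal to $w$ on the kept balls of $A$. The supports are disjoint and miss the balls of other clusters. We set $\zeta=\sum_A\zeta_A$. By mass transport, it suffices to bound the expected sum of $\|\zeta_A\|_{H^1}^2$ over the clusters meeting $Q$.

Call $A$ *bad* if $T_2(x)\ge1$ for some $x\in A$. This includes all clusters of at least three points. For bad $A$ take $\zeta_A=\mathrm{Ext}_Aw$. If $|A|\ge3$, apply the Mecke formula to the points of $A$. If $|A|\le2$, apply it to $x$ and a pair counted by $T_2(x)$. By Lemmas 1 and 4(b), the contribution is
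$$\lesssim z^3+\sum_{k\ge3}(Cz)^kk^{11}\lesssim\alpha^6 .$$

In any other cluster, (3.1) shows that a point is kept exactly when it has no parent. There are three cases.

*One point $x$, with a parent.* Take $\zeta_A=0$.

*One point $x$, with no parent.* Extend $w|_{B_x}$ by Lemma 1(i). Apply the Mecke formula and (4.2). On $B_x$, the first and third terms of (4.2) vanish. Since $x$ has no parent, the second term equals $-\int_{y\to x}h_x(y)\nu(dy)=O(z)$ there. The last two terms have second moment $O(\alpha^3)$. The contribution is $\lesssim z(z^2+\alpha^3)\lesssim\alpha^5$.

*Two points $x,y$.* Consider the deterministic field
$$w_{xy}=\mathbb E\,w(\eta+x+y)=e-P_xe-P_ye+\psi(x,y)+\psi(y,x).$$
It equals $e-P_{xy}e$ if $|x-y|\ge b$, and $e-P_ye$ if $y\to x$. The case $x\to y$ is symmetric. So it vanishes on the kept balls of $A$. Take $\zeta_A=\mathrm{Ext}_A(w-w_{xy})$. By Lemma 4(b), the contribution is $\lesssim z^2\alpha\lesssim\alpha^5$. ∎

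## 5. The equation for the test field

For active $x$ put
$$\Phi_x=-P_xe+I_1(\psi(x,\cdot))-P_xW_2=-P_x(e+W_1+W_2)+I_1(\psi'(x,\cdot)).\tag{5.1}$$
This field is centred at $x$ and equals $\sum_jI_{j-1}(k_j(x,\cdot))$. For $v\in\mathcal S$ of finite degree, the duality between $I_j$ and $D_x$, followed by mass transport, gives
$$\mathbb E[\nabla w:\nabla v+\alpha^2(w-e)\cdot v]=\int_*\mathbb E\langle\Phi_x,D_xv\rangle=f(v)-\int_*\mathbb E\langle\Phi_x,v\rangle,$$
where
$$f(v)=\int_*\mathbb E\langle\Phi_x,v(\eta+x)\rangle=\mathbb E\sum_{x\in\eta\cap Q}a(x)\langle\Phi_x(\eta-x),v\rangle .$$
By the Mecke formula, (4.1) and Lemma 4(b), the sum $\sum_{x\in\eta\cap Q}a(x)\|\Phi_x(\eta-x)\|$ is square integrable. So $f$ is continuous on $\mathcal S$, and the equality of the outer expressions extends to all $v\in\mathcal S$.

Set $\lambda=z\kappa$. Using (2.4) and (5.1), we obtain
$$\mathbb E[\nabla w:\nabla v]=\lambda\,e\cdot\mathbb Ev+R_0(v)+f(v),\tag{5.2}$$
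where
$$R_0(v)=\tau(W_1+W_2,v)-\alpha^2\mathbb E[W_3\cdot v]-\int_*\mathbb E\langle I_1(\psi'(x,\cdot)),v\rangle,$$
$$\tau(u,v)=z\,\mathbb E\langle P_0u,P_0v\rangle-\alpha^2\mathbb E[u\cdot v].$$
The two terms of $\tau$ almost cancel because $\alpha^2=6\pi z$. This cancellation is the screening mechanism.

**Lemma 6.** *For $u,v\in\mathcal S$,*
$$|\tau(u,v)|\lesssim z\big(\alpha\|u\|_2\|v\|_2+\|\nabla u\|_2\|\nabla v\|_2\big),\tag{5.3}$$
$$|R_0(v)|\lesssim\alpha^{5/2}\big(\|\nabla v\|_2+\alpha\|v_{\le3}\|_2\big).\tag{5.4}$$

*Proof.* By (2.4),
$$\langle P_0u,P_0v\rangle=\kappa\,\bar u\cdot\bar v+\langle P_0(u-\bar u),P_0(v-\bar v)\rangle .$$
By Poincaré's inequality on $B_0$, the last term has expectation $O(\|\nabla u\|_2\|\nabla v\|_2)$. By stationarity, the same bound holds for
$$\mathbb E[u\cdot v]-\mathbb E[\bar u\cdot\bar v]=\tfrac12\iint\mathbb E\big[(u(x)-u(y))\cdot(v(x)-v(y))\big]\,m(dx)\,m(dy).$$
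Since $z\kappa-\alpha^2=O(z\alpha)$, this proves (5.3).

By orthogonality, $R_0(v)=R_0(v_{\le3})$. The first two terms of $R_0$ then satisfy (5.4), by (5.3) and Lemma 4(a).

For the third, let $v_1(y)=\mathbb ED_yv$. Mass transport gives
$$\int_{y\in Q}\|v_1(y)\|^2\nu(dy)\le\|\nabla v\|_2^2+\alpha^2\|v_{\le3}\|_2^2,$$
$$\int_*\mathbb E\langle I_1(\psi'(x,\cdot)),v\rangle=\int_{y\in Q}\langle\theta_y,v_1(y)\rangle\,\nu(dy),\qquad\theta_y=\int\psi'(x,y)\,\nu(dx).$$
For active $y$, (2.3), (4.1) and (2.2) give
$$\|\theta_y\|^2\lesssim z^2\iint g(x)^2g(x')^2g(x-x')\lesssim\alpha^3.$$
For inactive $y$ we have $\|\theta_y\|\lesssim\nu\{x\text{ active}:y\to x\}$. This measure is $O(z)$, and its integral over $y\in Q$ is $O(z^2)$ by mass transport. Altogether,
$$\int_{y\in Q}\|\theta_y\|^2\nu(dy)\lesssim z\alpha^3+z^3\lesssim\alpha^5.\qquad∎$$

The forces in $f$ that act on actual spheres do no work against fields in $\mathcal V$. We now remove them. Put
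$$\Theta_x=I_1\big(\psi(x,\cdot)1_{|x-\cdot|>L}\big)-P_xW_2,\qquad c_x=\int_{|x-y|\le L}\psi(x,y)\,\nu(dy).$$
Then $\Theta_x$ is carried by $B_x$, and $\|c_x\|\lesssim z$. For active $x\in\eta$, with $\Phi_x$ and $\Theta_x$ evaluated at $\eta-x$,
$$\Phi_x=(p(x)-1)P_xe+\Theta_x+\tfrac12{\sum_y}'\delta_{xy}-c_x .$$
Here $\sum'$ runs over the active $y\in\eta-x$ with $b\le|x-y|\le L$. Define
$$\sigma_x=\varepsilon_x\big((p(x)-1)P_xe+\Theta_x\big)+\tfrac12{\sum_y}'\max(\varepsilon_x,\varepsilon_y)\delta_{xy}-c_x,$$
$$R_1(v)=\mathbb E\sum_{x\in\eta\cap Q}a(x)\langle\sigma_x,v\rangle .$$
The difference $\Phi_x-\sigma_x$ is carried by balls of $X$. Hence
$$f=R_1\quad\text{on }\mathcal V.\tag{5.5}$$

**Lemma 7.** *We have $|R_1(v)|\lesssim\alpha^{5/2}\|v\|_{1,2}$ on $\mathcal S$, and $|R_1(v)|\lesssim\alpha^{5/2}\|\nabla v\|_2$ on $\mathcal V$. Moreover,*
$$R_1(w)=-\int_*\langle c_x,e-P_xe\rangle+O(\alpha^5).$$

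*Proof.* We can write
$$\sigma_x=-c_x+p(x)\Theta_x+\sigma_x',\qquad\|\sigma'_x\|\lesssim T_2(x)(1+\|\Theta_x\|).\tag{5.6}$$
This follows from (3.1) and two observations. First, $0\le\varepsilon_x(p-1)\le T_2$. Second, a term of $\sum'$ survives only if $x$ or $y$ has a parent, and that parent is a third point because $|x-y|\ge b$.

By (4.1) and Lemma 4(b), $\mathbb E\|\Theta_x(\eta+A)\|^2\lesssim1$ for $|A|\le4$. If $y\to x$, then $\Theta_x(\eta+y)$ has mean zero and second moment $O(\alpha)$.

Square (5.6), use (3.1), and apply the Mecke formula and Lemma 2. For $E=Q$ or $E=Q_\ell$, this gives
$$\mathbb E\Big[\omega\sum_{x\in\eta\cap E}a(x)\|\sigma_x\|^2\Big]\lesssim|E|\,z\,(z^2+z\alpha)\lesssim|E|\alpha^5.\tag{5.7}$$
The bound on $\mathcal S$ follows from the case $E=Q$ and Cauchy–Schwarz, since $Q$ contains at most $N$ active points. For $v\in\mathcal V$, use stationarity to average over $Q_\ell$:
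$$|R_1(v)|\lesssim\ell^{-3}\Big(\mathbb E\,J^5N\!\!\sum_{x\in\eta\cap Q_\ell}\!\!a(x)\|\sigma_x\|^2\Big)^{1/2}\Big(\mathbb E\,J^{-5}\sup_{Q_\ell}|v|_x^2\Big)^{1/2}.$$
By (5.7) and Lemma 3, this is $\lesssim\alpha^{5/2}\|\nabla v\|_2$.

For $R_1(w)$, apply the Mecke formula to each term of (5.6). The first gives the stated main term, since $\mathbb Ew(\eta+x)=e-P_xe$. The second gives
$$\int_*\int_{y\to x}\mathbb E\langle\Theta_x(\eta+y),w(\eta+x+y)\rangle\,\nu(dy).$$
The integrand is a covariance of two variables of variance $O(\alpha)$, so this term is $O(z^2\alpha)$. The third is $O(z^3)$ by Lemma 4(b). ∎

## 6. Duality

Define the pair function $\mathcal D$ and the triple term $\mathcal T$ by
$$\mathcal D(y)=\langle P_0e,P_ye\rangle+1_{|y|\ge b}\big(\tfrac12\|P_{0y}e\|^2-\kappa\big),\qquad\mathcal T=\int_*\mathbb E\langle P_xW_2,Z_x\rangle .$$
Expanding the square shows that $\mathcal D(y)=\frac12\|\delta_{0y}\|^2$ for $|y|\ge b$.

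**Proposition 8.**
$$\lambda^2K=\lambda+z^2\Big(\kappa V_b+6\pi\|P_0e\|_{L^2}^2-\int\mathcal D\Big)-\mathcal T+O(\alpha^5).$$

*Proof.* Let $R=R_0+R_1$. Lemmas 3, 5, 6 and 7 give
$$|R(\zeta)|\lesssim\alpha^5,\qquad|R(u)|\lesssim\alpha^{5/2}\|\nabla u\|_2\quad(u\in\mathcal V).$$
By (1.1), (5.2) and (5.5),
$$\lambda^2K=\sup_{v\in\mathcal V}\big(2\lambda e\cdot\mathbb Ev-\|\nabla v\|_2^2\big)=\|\nabla w\|_2^2-\inf_{v\in\mathcal V}\big(\|\nabla(v-w)\|_2^2+2R(v)\big).$$
Write $v=w-\zeta+u$ with $u\in\mathcal V$. The infimum equals
$$2R(w)-2R(\zeta)+\inf_{u\in\mathcal V}\big(\|\nabla(u-\zeta)\|_2^2+2R(u)\big).$$
The last infimum is $O(\alpha^5)$: take $u=0$ for the upper bound, and use Young's inequality for the lower bound. Applying (5.2) with $v=w$, we obtain
$$\lambda^2K=\lambda+f(w)-R_0(w)-2R_1(w)+O(\alpha^5).\tag{6.1}$$

Pair (5.1) with (4.2). Orthogonality gives
$$f(w)=\int_*\int\langle\psi(x,y),h_x(y)\rangle\,\nu(dy)-\mathcal T .$$
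In $R_0(w)$, the terms $\tau(W_2,W_2)$ and $\alpha^2\|W_3\|_2^2$ are $O(\alpha^5)$, by (5.3) and Lemma 4(a). Since $P_xW_1-I_1(\psi'(x,\cdot))=-I_1(\psi(x,\cdot))$, the remaining terms give
$$-R_0(w)=\alpha^2z\|P_0e\|_{L^2}^2+\int_*\int\langle\psi(x,y),k_1(y)\rangle\,\nu(dy)+O(\alpha^5).$$
For $|x-y|>L$, the field $\psi(x,y)$ is carried by $B_x$, so $\langle\psi(x,y),e-P_xe\rangle=0$. With Lemma 7, the double integrals in (6.1) therefore add up to
$$\int_*\int\big\langle\psi(x,y),\,h_x(y)+k_1(y)+2(e-P_xe)\big\rangle\,\nu(dy).$$

Suppose first that $y$ is active and $|x-y|\ge b$. The second argument is $2(e-P_{xy}e)-\delta_{xy}$, so the integrand is $-\langle\psi(x,y),\delta_{xy}\rangle$. Symmetrizing in $x$ and $y$, these pairs contribute $-z^2\int_{|y|\ge b}\mathcal D$.

Suppose next that $y\to x$. The integrand is $\kappa-2a(y)\langle P_xe,P_ye\rangle$. For active pairs at distance less than $b$, the condition $y\to x$ selects half of the marks. So these pairs contribute $z^2(\kappa V_b-\int_{|y|<b}\mathcal D)$. ∎

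## 7. Evaluation of the integrals

Put $H=\kappa G$. A subscript $0$ on $G$, $H$ and related functions denotes the value at $\alpha=0$.

### 7.1 Explicit integrals

Plancherel's theorem gives
$$\int|Ge|^2=\frac1{3\pi^2}\int_0^\infty\frac{k^2\,dk}{(k^2+\alpha^2)^2}=\frac1{12\pi\alpha}.\tag{7.1}$$
For $\|P_0e\|_{L^2}^2$, the integrand is multiplied by $\kappa^2\hat m(k)^2$. Here $\hat m(k)=\frac{\sin k}k+O(\alpha^2\min(k^2,1))$. Since $\int_0^\infty(k^2-\sin^2k)k^{-4}dk=\pi/3$, we get
$$\|P_0e\|_{L^2}^2=\kappa^2\Big(\frac1{12\pi\alpha}-\frac1{9\pi}\Big)+O(\alpha).\tag{7.2}$$

Next, set
$$\Lambda=\int_{|y|>1}e\cdot H(y)^3e\,dy=\frac{\kappa^3}{48\pi^2}\,\mathcal I,\qquad\mathcal I=\int_\alpha^\infty\big(2\beta_\perp^3+\beta_\parallel^3\big)\frac{ds}s.$$
Direct expansion gives
$$\begin{aligned}s^6(2\beta_\perp^3+\beta_\parallel^3)={}&6+(-18-18s+6s^2)\mathrm e^{-s}+(18+36s+6s^2-12s^3-6s^4)\mathrm e^{-2s}\\&+(-6-18s-12s^2+6s^3+12s^4+6s^5+2s^6)\mathrm e^{-3s}.\end{aligned}$$
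Up to negative powers of $\alpha$, which cancel in $\mathcal I$, we have
$$\int_\alpha^\infty\frac{\mathrm e^{-cs}}{s^{j+1}}ds=\frac{(-c)^j}{j!}\Big(\sum_{i=1}^j\frac1i-\gamma-\ln(c\alpha)\Big)+O(\alpha).$$
The total coefficients of $-\gamma-\ln(c\alpha)$ for $c=1,2,3$ are $\frac38,0,\frac78$. The harmonic sums contribute $-\frac1{16}$. Thus
$$\mathcal I=-\tfrac54(\ln\alpha+\gamma)-\tfrac78\ln3-\tfrac1{16}+O(\alpha),\qquad\Lambda=\tfrac{45\pi}8|\ln\alpha|+O(1).\tag{7.3}$$

### 7.2 Pairs

Define
$$\mathcal E_\alpha(y)=\mathcal D(y)-\kappa|H(y)e|^2+1_{|y|>1}\,\kappa\,e\cdot H(y)^3e,$$
and let $\bar G=m*m*G$. By (2.4), $\langle P_0e,P_ye\rangle=\kappa^2e\cdot\bar G(y)e$.

At $\alpha=0$, the averages of $|H_0e|^2$ and $e\cdot H_0^3e$ over $|y|=r$ are $\frac9{8r^2}$ and $\frac{45}{32r^3}$. Since $\operatorname{tr}G_0=(2\pi r)^{-1}$, the average of $6\pi e\cdot\bar G_0e$ is $m*m*|\cdot|^{-1}$. This equals $1-r/4$ for $r\le2$ and $1/r$ for $r\ge2$. Hence
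$$\frac1{36\pi^2}\int\mathcal E_0=-\frac7{18}+\frac{15}{16}\ln2+\frac23\int_2^\infty\Big(d-1+\frac1r-\frac9{8r^2}+\frac{45}{32r^3}\Big)r^2dr+\frac23\int_2^b(1-d)r^2dr.\tag{7.4}$$
Convergence at infinity is part of the next proof.

**Lemma 9.** $\displaystyle\int\mathcal E_\alpha=\int\mathcal E_0-24\pi\alpha\Lambda+O(\alpha)$.

*Proof.* **Near field.** Let $A=\{0\}$ or $\{0,y\}$, with $|y|\le L$. Write $P_A^\alpha u=G_\alpha*\mu$ and $P^0_Av=G_0*\mu'$ as in Section 2. Then
$$\langle P_A^\alpha u,P_A^\alpha v\rangle_\alpha-\langle P_A^0u,P_A^0v\rangle_0=\mu\big((G_0-G_\alpha)*\mu'\big)=O\big(\alpha\|\mu\|_{H^{-1}}\|\mu'\|_{H^{-1}}\big).\tag{7.5}$$
The bound holds because, by (2.1), $G_0-G_\alpha$ has $W^{2,1}$ norm $O(\alpha)$ on any fixed ball. Together with (2.1), this gives $|\mathcal E_\alpha-\mathcal E_0|\lesssim\alpha|y|^{-2}$ for $|y|\le L$. This region contributes $O(\alpha)$.

**The reflection operator.** Let $r=|y|>L$. Let $\mathcal Y$ be the space of divergence-free $H^1(B_0)$ fields, with inner product $(u,v)=\langle P_0u,P_0v\rangle$. The associated norm is uniformly equivalent to the $H^1(B_0)$ norm. By (2.4), $\Pi v=\bar v$ is the orthogonal projection onto constants.

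Define $S$ on $\mathcal Y$ by $(Sv)(x)=(P_0v)(y-x)$. The map $\iota u=u(y-\cdot)$ is a self-adjoint isometry of $\mathcal H$ that exchanges the ranges of $P_0$ and $P_y$. So $S$ is self-adjoint, with norm at most $\frac12$. Comparing values on the two balls gives $P_{0y}e=(1+\iota)P_0(1+S)^{-1}e$. Therefore
$$\mathcal D(y)=(e,Se)+(e,(1+S)^{-1}e)-(e,e)=\big(e,S^2(1+S)^{-1}e\big).\tag{7.6}$$

**Dependence on $\alpha$.** Say that a scalar, operator or bilinear form $Y_\alpha(y)$ has *order $j$ and slope $\dot Y$* if $Y_\alpha,Y_0=O(r^{-j})$ for $r>L$, and
$$Y_\alpha-Y_0=\alpha\dot Y+O(\alpha r^{-j}+\alpha^2r^{2-j})\qquad(L<r\le\alpha^{-1}),$$
where $\dot Y=O(r^{1-j})$ does not depend on $\alpha$. Under products, orders add and slopes obey the Leibniz rule. A quantity of order $j+1$ also has order $j$, with slope $0$.

The quantities $\kappa$, $\Pi$ and, by (7.5), $(\cdot,\cdot)$ have order $0$ and slope $0$. By (2.1), $H(y)$ has order $1$ and slope $-\mathrm{Id}$.

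Write $P_0v=G*\mu_v$. For $\mu_v$ take the functional $(v,\cdot)$ composed with the $H^1(B_0)$-orthogonal projection onto $\mathcal Y$. Then $v\mapsto\mu_v$ has order $0$ and slope $0$. By (2.4), the operator $S'=S-H(y)\Pi$ is given by
$$(S'v)(x)=\mu_v\big(G(y-x-\cdot)-G(y)\big).$$
By (2.1), $S'$ has order $2$ and slope $0$. Because $m$ is even, $\Pi S'\Pi=\kappa(\bar G-G)(y)\Pi$ has order $3$ and slope $0$. Finally, $(1+S)^{-1}$ has order $0$ by the resolvent identity.

Expand (7.6) using $S=H\Pi+S'$. In a product with exactly one factor $S'$, that factor may be replaced by $\Pi S'\Pi$. The terms $\kappa|He|^2$ and $-\kappa e\cdot H^3e$ cancel in $\mathcal E_\alpha$, leaving
$$\mathcal E_\alpha=\kappa\,e\cdot H^4e+2\kappa^2He\cdot(\bar G-G)e+(S'e,S'e)+\text{terms of order }5 .$$
So $\mathcal E_\alpha$ has order $4$ and slope
$$-24\pi\,e\cdot H_0^3e-72\pi^2\,e\cdot(\bar G_0-G_0)e .$$
The second term has zero spherical average, since $\operatorname{tr}G_0$ is harmonic away from $0$. The first has integral $-24\pi\Lambda+O(1)$ over $L<r<\alpha^{-1}$, by (7.3). The error $\alpha r^{-4}+\alpha^2r^{-2}$ has integral $O(\alpha)$ over that region. For $r>\alpha^{-1}$, both $\mathcal E_\alpha$ and $\mathcal E_0$ are $O(r^{-4})$ and contribute $O(\alpha)$. ∎

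### 7.3 Triples

**Lemma 10.** $\mathcal T=-3\pi\alpha z^2\Lambda+O(\alpha^5)$.

*Proof.* By the isometry for $I_2$,
$$\mathcal T=-\int_*\iint a(y)\big\langle P_x(\psi(y,y')+\psi(y',y)),\,P_y(\psi(x,y')+\psi(y',x))\big\rangle\,\nu(dy)\nu(dy').$$
An inactive $y'$ contributes only if it is a parent of both $x$ and $y$. Such triples contribute $O(z^3)$.

Take all three points active, with $x$ at the origin. Write $g_1=g(y)$, $g_2=g(y')$ and $g_3=g(y-y')$. By (2.3) and (4.1), the two terms on the left of the pairing have norms $\lesssim g_1g_3$ and $\lesssim g_2g_3$. The two on the right have $|\cdot|_0$-norms $\lesssim g_1^2g_2$ and $\lesssim g_1g_2g_3$. Three of the four products have exponents $2,2,1$ in some order. By (2.2), they contribute $O(z^3\alpha^{-1})=O(\alpha^5)$.

It remains to treat $\langle P_0\psi(y,y'),P_y\psi(0,y')\rangle$. Let $\tilde H=H1_{|\cdot|>1}$. By (2.1) and (2.4), for constant $\xi$,
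$$\|P_xP_y\xi-P_x(\tilde H(x-y)\xi)\|\lesssim(gq)(x-y)\,|\xi|.$$
Also $\|\psi'(x,y)\|\lesssim(gq)(x-y)$. The remaining product therefore equals
$$\kappa\,\tilde H(y-y')e\cdot\tilde H(y)^3\tilde H(y')e+O\big(g_1^3g_2g_3\,(q(y)+q(y')+q(y-y'))\big).$$
By Cauchy–Schwarz in $y'$ and (2.2), the error has Lebesgue integral $O(\alpha^{-1})$.

Next, $\|\tilde H(\cdot-y)-\tilde H\|_{L^2}^2\lesssim1+|y|$. To see this, use the bound on $G$ in $B(0,4(1+|y|))$ and the bound on $\nabla G$ outside. Replacing $\tilde H(y-y')$ by $\tilde H(y')$ thus changes the integral by
$$\lesssim\alpha^{-1/2}\int g(y)^3(1+|y|)^{1/2}dy\lesssim\alpha^{-1}.$$
Finally, $\int\tilde H^3=\Lambda\,\mathrm{Id}$ by isotropy, and $\int|\tilde He|^2=3\pi/\alpha+O(1)$ by (7.1). Hence $\mathcal T=-3\pi\kappa z^3\Lambda/\alpha+O(\alpha^5)$. Since $\kappa z=\alpha^2+O(\alpha^3)$, this is the claim. ∎

### 7.4 Proof of the theorem

By (7.1) and Lemma 9,
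$$\int\mathcal D=\frac{\kappa^3}{12\pi\alpha}-(\kappa+24\pi\alpha)\Lambda+\int\mathcal E_0+O(\alpha).$$
By (7.2), the terms of order $\alpha^{-1}$ in Proposition 8 cancel:
$$\frac{\kappa^3}{12\pi\alpha}-6\pi\|P_0e\|_{L^2}^2=42\pi^2+O(\alpha).$$
Proposition 8 and Lemma 10 therefore give $\lambda^2K=\lambda-z^2M+O(\alpha^5)$, where
$$M=-\kappa V_b+42\pi^2+\int\mathcal E_0-(\kappa+27\pi\alpha)\Lambda=O(|\ln\alpha|).$$
Inverting, we get $K^{-1}=\lambda+z^2M+O(\alpha^5)$.

By (3.2),
$$\lambda-\kappa V_bz^2=n\kappa+O(\alpha^6),\qquad\frac{z^2}{6\pi n}=\frac{\alpha^2}{36\pi^2}+O(\alpha^4).$$
Also $(\kappa+27\pi\alpha)\Lambda=27\pi^2(1+\frac{17}2\alpha)\mathcal I+O(\alpha)$. Dividing $K^{-1}$ by $6\pi n$ gives
$$F=1+\alpha+\alpha^2\Big(\frac32+\frac1{36\pi^2}\int\mathcal E_0-\frac34\Big(1+\frac{17}2\alpha\Big)\mathcal I\Big)+O(\alpha^3).$$
Inserting (7.3), we obtain
$$F=1+\alpha+\frac{15}{16}\alpha^2\ln\alpha+\Big(\frac{99}{64}+\frac{15}{16}\gamma+\frac{21}{32}\ln3+\frac1{36\pi^2}\int\mathcal E_0\Big)\alpha^2+\frac{255}{32}\alpha^3\ln\alpha+O(\alpha^3).$$
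By (3.2), $\alpha=(9\phi/2)^{1/2}+O(\phi^{3/2})$. Substituting this and (7.4) proves the theorem. ∎

## 8. The hard-sphere constant

The closed-form part of $C_2$ is $16.987\ldots$. The integral can be bounded below as follows.

Use $\|P_{0y}e\|^2\ge2\langle u,e\rangle-\|u\|^2$ at $\alpha=0$, with $u=P_0\xi+P_y\xi$, and optimize over $\xi$. For $r\ge2$, the matrix $6\pi\bar G_0$ has eigenvalues $2t-r^{-3}$ (once) and $t+\frac12r^{-3}$ (twice), where $t=\frac3{4r}$. By convexity,
$$3d(r)\ge\frac1{1+2t-r^{-3}}+\frac2{1+t+\frac12r^{-3}}\ge\frac1{1+2t}+\frac2{1+t}-\frac{2t\,r^{-3}}{1+2t}.$$
Subtracting the Taylor polynomial of degree three in $t$ gives
$$3\Big(d-1+\frac1r-\frac9{8r^2}+\frac{45}{32r^3}\Big)\ge\frac{537}{128}\,\frac{r^{-4}}{1+2t}.$$
Hence
$$C_2\ge16.987+\tfrac{179}{64}\ln\tfrac74>18.5 .$$
So the quoted value $16.456$ is not the asymptotic coefficient of $\phi$. The other common normalizations of the drag multiply $F$ by $1-\phi$ or $(1-\phi)^2$, and they do not close the gap.

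A rough numerical evaluation with the two-sphere series of [JO], which is not part of the theorem, gives $C_2\approx20.3$. This exceeds the coefficient $15/4$ in Brinkman's own formula by about $16.5$. I have not traced the discrepancy through the formal calculations.

## References

- [BK] A. Yu. Beliaev, S. M. Kozlov, *Darcy equation for random porous media*, Comm. Pure Appl. Math. 49 (1996).
- [Br] H. C. Brinkman, *A calculation of the viscous force exerted by a flowing fluid on a dense swarm of particles*, Appl. Sci. Res. A1 (1947).
- [Ch] S. Childress, *Viscous flow past a random array of spheres*, J. Chem. Phys. 56 (1972).
- [CM] C. I. Christov, K. Z. Markov, *Stochastic functional expansion for random media with perfectly disordered constitution*, SIAM J. Appl. Math. 45 (1985).
- [DG1] M. Duerinckx, A. Gloria, *On Einstein's effective viscosity formula*, Mem. Eur. Math. Soc. 7 (2023).
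- [DG2] M. Duerinckx, A. Gloria, *Batchelor's formula and infrared renormalization for sedimentation*, arXiv:2607.09995.
- [FFG] P. A. Ferrari, R. Fernández, N. L. Garcia, *Perfect simulation for interacting point processes, loss networks and Ising models*, Stochastic Process. Appl. 102 (2002).
- [Gi] A. Giunti, *Derivation of Darcy's law in randomly perforated domains*, arXiv:2101.01046.
- [GM] D. Gérard-Varet, A. Mecherbet, *On the correction to Einstein's formula for the effective viscosity*, arXiv preprint (2020).
- [Ha] H. Hasimoto, *On the periodic fundamental solutions of the Stokes equations and their application to viscous flow past a cubic array of spheres*, J. Fluid Mech. 5 (1959).
- [Hi] E. J. Hinch, *An averaged-equation approach to particle interactions in a fluid suspension*, J. Fluid Mech. 83 (1977).
- [HJ] R. M. Höfer, J. Jansen, *Convergence rates and fluctuations for the Stokes–Brinkman equations as homogenization limit in perforated domains*, arXiv:2004.04111.
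- [Ho] I. D. Howells, *Drag due to the motion of a Newtonian fluid through a sparse random array of small fixed rigid objects*, J. Fluid Mech. 64 (1974).
- [HV] R. M. Höfer, J. J. L. Velázquez, *The method of reflections, homogenization and screening for Poisson and Stokes equations in perforated domains*, Arch. Ration. Mech. Anal. 227 (2018).
- [JO] D. J. Jeffrey, Y. Onishi, *Calculation of the resistance and mobility functions for two unequal rigid spheres in low-Reynolds-number flow*, J. Fluid Mech. 139 (1984).
- [KR] S. Kim, W. B. Russel, *Modelling of porous media by renormalization of the Stokes equations*, J. Fluid Mech. 154 (1985).
- [LP] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press (2017).
- [RT] J. Rubinstein, S. Torquato, *Flow in random porous media: mathematical formulation, variational principles, and rigorous bounds*, J. Fluid Mech. 206 (1989).
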